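\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}

\begin{document}
\title[Spectral determinant and elliptic Painlev\'e equation]
{Spectral determinant of Ruijsenaars-van Diejen operator and $\tau$-function of elliptic Painlev\'e equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that the spectral determinant of the Ruijsenaars-van Diejen operator, with eight arbitrary complex couplings, is a $\tau$-function of Sakai's elliptic Painlev\'e equation. It is entire in the energy and the couplings, it is invariant under $W(E_8)$, and it satisfies all the Hirota equations on the $E_8$ lattice. The nome and the step of the operator, which are assumed to be multiplicatively independent, become the step and the nome of the Painlev\'e equation.
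\end{abstract}
\maketitle

\section{Introduction}
In its elliptic form, Heun's equation is a Schr\"odinger equation whose energy is the accessory parameter. Its elliptic difference analogue is the equation $A(x)F=EF$ for the Ruijsenaars-van Diejen operator \cite{vD,R15}
\begin{equation}
A(x)=V(z)T_q+V(1/z)T_q^{-1}+U(z),\qquad
V(z)=\frac{\prod_{i=1}^8\theta((pq)^{1/2}u_iz;p)}{\theta(z^2;p)\theta(qz^2;p)}. \label{eq:A}
\end{equation}
Here $T_qF(z)=F(qz)$, $\theta(z;p)=(z;p)_\infty(p/z;p)_\infty$, and $U$ is the elliptic function in Eq.~(\ref{eq:U}). With $e(t)=\exp(2\pi\sqrt{-1}\,t)$, the parameters are
\[
p=e(\delta),\quad q=e(\sigma),\quad u_i=e(x_i),\qquad \mathrm{Im}\,\delta>0,\quad \mathrm{Im}\,\sigma>0,\quad x\in\C^8 .
\]
The $q$-Heun equation and its variants are limits of this equation \cite{Tak}.

Sasaki, Takagi and Takemura \cite{STT} found these limiting equations by restricting Lax equations to exceptional curves of the initial-value spaces of $q$-Painlev\'e equations. The coordinate on the curve becomes the accessory parameter. Noumi, Ruijsenaars and Yamada \cite{NRY} found $A(x)F=EF$ itself in the Lax equation of Sakai's elliptic Painlev\'e equation \cite{Sak}. Such identifications hold for every $E$, so they do not detect the eigenvalues. On the other hand, Ruijsenaars \cite{R15} proved that the spectrum of $A(x)$ is discrete and $W(E_8)$-invariant for couplings in a real ball, and he took this as a sign of a relation with Sakai's equation. It is remarked in \cite{NRY} that the common symmetry lacks a fundamental explanation.

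In this paper we prove that the spectrum itself solves the elliptic Painlev\'e equation.

We use the bilinear form of that equation due to Ohta, Ramani and Grammaticos \cite{ORG}, as formulated by Noumi \cite{N}. See \cite{KMNOY,N} for the passage to Sakai's form. Let $v_1,\dots,v_8$ be the standard basis of $\C^8$, with the bilinear form $(v_i|v_j)=\delta_{ij}$, and set $\phi=\frac12(v_1+\dots+v_8)$. The lattice $Q(E_8)$ is generated by $\phi$ and the vectors $v_i\pm v_j$. A \emph{frame} is an orthonormal triple $a_1,a_2,a_3$ such that all $a_i\pm a_j$, including $2a_i$, lie in $Q(E_8)$. Up to order and signs there are $7560$ frames, and $W(E_8)$ permutes them transitively \cite[\S1]{N}. A function $\tau(x)$ is a \emph{$\tau$-function of the elliptic Painlev\'e equation} if
\begin{equation}
\sum_{(i,j,k)}[(a_j\pm a_k|x)]\,\tau(x\pm a_i\delta)=0,\qquad [t]=e(-t/2)\theta(e(t);q), \label{eq:ORG}
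\end{equation}
for every frame. The sum is over the cyclic permutations of $(1,2,3)$, and a double sign in the argument of a function means the product over both signs.

Throughout the paper we assume the non-resonance condition
\begin{equation}
p^m\neq q^n\qquad ((m,n)\in\Z^2\setminus\{(0,0)\}). \label{eq:nonres}
\end{equation}
For every $x\in\C^8$ we define the eigenvalues $E_0(x),E_1(x),\dots$ of $A(x)$ by a regularity condition on $\C^*$. For suitable real parameters they are the Hilbert space eigenvalues. Our main result (Theorems \ref{thm:det}, \ref{thm:E8} and \ref{thm:main}) is that
\begin{equation}
\Xi(E;x)=\prod_{n=0}^\infty q^n\,(E_n(x)-E) \label{eq:Xi}
\end{equation}
is an entire $W(E_8)$-invariant function, and that for every $\kappa\in\C$
\begin{equation}
\tau(x)=\Xi\bigl(\kappa\,e(-(x|x)/2\delta);x\bigr) \label{eq:tau}
\end{equation}
satisfies all the equations (\ref{eq:ORG}). Note that the operator has the nome $p$ and the step $q$, while Eq.~(\ref{eq:ORG}) has the nome $q$ and the step $p$.

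The formal limit $p\to0$ illustrates the statement, although it is not used in the proofs. Take the frame
\[
2a_1=v_1+v_2+v_3+v_4,\quad 2a_2=v_1+v_2-v_3-v_4,\quad 2a_3=v_1-v_2+v_3-v_4,
\]
and set $\zeta_i=e((a_i|x))$. After a gauge transformation, $A(x+a_i\delta)$ tends to an Askey-Wilson operator with the eigenvalues $q^{-n}+\zeta_i^{-2}q^{n+1}+\zeta_i^{-1}c_0$, where $c_0$ does not depend on $i$. For $A(x-a_i\delta)$ we invert $\zeta_i$. If $E=c_0+b+q/b$, then
\begin{align*}
\Xi(E/\zeta_i;x+a_i\delta)&\to(b/\zeta_i;q)_\infty(q/(b\zeta_i);q)_\infty,\\
\Xi(E\zeta_i;x-a_i\delta)&\to(b\zeta_i;q)_\infty(q\zeta_i/b;q)_\infty .
\end{align*}
The product of the two limits is $\theta(b\zeta_i^{\pm1};q)$, and Eq.~(\ref{eq:ORG}) becomes the three-term identity of Weierstrass.

The idea that a spectral determinant should be a discrete Painlev\'e $\tau$-function comes from the correspondence between topological strings and spectral theory \cite{GHM}. It was proposed for $q$-Painlev\'e III$_3$ by Bonelli, Grassi and Tanzini \cite{BGT} and for $q$-Painlev\'e VI in \cite{BGKNT}. Those proposals concern operators with $|q|=1$, which we do not treat. For differential operators see \cite{BGG}, and for conjectural quantization conditions in the elliptic Ruijsenaars model see \cite{HSZ}. Fredholm determinants of a different kind, attached to Riemann-Hilbert problems, give $\tau$-functions of $q$-Painlev\'e III$_3$ \cite{G} and $q$-Painlev\'e VI \cite{DR}. The elliptic hypergeometric $\tau$-functions of \cite{Ra,N} are defined on a union of hyperplanes, whereas Eq.~(\ref{eq:tau}) is a one-parameter family of solutions on the whole of $\C^8$. The exchange of $p$ and $q$ is familiar from the monodromy theory of Krichever \cite{Kr} and Rains \cite{Ra}, which guided our argument.

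In section \ref{sec:det} we construct the determinant. In section \ref{sec:E8} we prove its $W(E_8)$-invariance by the kernel function method of Ruijsenaars. Section \ref{sec:Hirota} contains the proof of the Hirota equations. The key point there is that sixteen neighbouring determinants are values of a single solution of an auxiliary difference equation. In section \ref{sec:ini} we return to the initial-value space and the accessory parameter.

\section{Ruijsenaars-van Diejen operator and its spectral determinant}\label{sec:det}

We write $\theta(z)=\theta(z;p)$, so that $\theta(pz)=\theta(1/z)=-z^{-1}\theta(z)$, and
\[
(z;p,q)_\infty=\prod_{m,n\geq0}(1-p^mq^nz),\qquad \Gamma(z)=\frac{(pq/z;p,q)_\infty}{(z;p,q)_\infty}.
\]
Then $\Gamma(qz)=\theta(z)\Gamma(z)$. Fractional powers of $p,q,u_i$ are defined through $\delta,\sigma,x_i$. The letter $\epsilon$ denotes a sign. A function is \emph{symmetric} if it is invariant under $z\to1/z$. We call $x$ \emph{generic} if $1,\delta,\sigma,x_1,\dots,x_8$ are linearly independent over $\mathbb Q$.

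\subsection{The operator and its domain} $ $

Set $\chi(z)=\theta(z)^2/\theta(q^{\pm1/2}z)$ and
\begin{gather}
U(z)=-\frac{q}{2\theta(q^{1/2})^2}\sum_{\omega\in\{1,-1,p^{1/2},-p^{1/2}\}}\Pi_\omega\,\chi(z/\omega), \label{eq:U}\\
\Pi_\epsilon=\prod_{i=1}^8\theta(\epsilon p^{1/2}u_i),\qquad
\Pi_{\epsilon p^{1/2}}=p\prod_{i=1}^8u_i^{1/2}\theta(\epsilon pu_i). \nonumber
\end{gather}
Then $A(x)$ is the operator $A_+$ of \cite{R15,NRY}, up to an additive constant. With $\mu=pq\prod_iu_i^{1/2}$ we have
\begin{equation}
\begin{gathered}
V(pz)=\mu^{-2}V(z),\qquad U(pz)=U(1/z)=U(z),\\
U+\mu^jV\ \text{is regular at}\ z=\epsilon p^{j/2}q^{-1/2}\quad(j\in\Z).
\end{gathered}\label{eq:UV}
\end{equation}
It is enough to check the last property for $j=0,1$. There, with $\omega=\epsilon p^{j/2}$, both $\mu^jV$ and $-U$ have the same principal part as $\Pi_\omega/\{2\theta(1/q)\theta(q^{1/2}z/\omega)\}$.

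As in \cite{R15}, we apply the gauge transformation by
\[
P(z)=\prod_{i=1}^8((pq)^{1/2}u_i^{-1}z^{\pm1};p,q)_\infty .
\]
It gives
\begin{gather}
L(x)=PA(x)P^{-1}=\alpha(z)T_q+\alpha(1/z)T_q^{-1}+U(z),\nonumber\\
\alpha(z)=\frac{\prod_i((pq)^{1/2}u_i^{\pm1}z;p)_\infty}{\theta(z^2)\theta(qz^2)}=\frac{c(z)}{c(qz)},\label{eq:alpha}\\
c(z)=\frac{(pq/z^2;p,q)_\infty}{(z^2;p,q)_\infty}\prod_{i=1}^8((pq)^{1/2}u_i^{\pm1}z;p,q)_\infty .\nonumber
\end{gather}

A \emph{node} is a point $\xi=\epsilon p^{j/2}q^{k/2}$ with integers $j,k\geq1$. Thus $(pq/z^2;p,q)_\infty=\prod_\xi(1-\xi/z)$. Set $\xi^*=\epsilon p^{j/2}q^{-k/2}$ and
\begin{equation}
\gamma_\xi(x)=\mu^{jk}\frac{P(\xi)}{P(\xi^*)}=\mu^{jk}\prod_{i=1}^8\prod_{l\in I_j}\prod_{n\in I_k}(1-\epsilon p^lq^n/u_i), \label{eq:gamma}
\end{equation}
where $I_j=\{\frac{1-j}2,\frac{3-j}2,\dots,\frac{j-1}2\}$. This is an entire function of $x$, and a change of the sign of one $x_i$ multiplies it by $(-\epsilon)^{jk}$. Let $\cF(x)$ be the space of symmetric holomorphic functions $H$ on $\C^*$ such that
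\begin{equation}
H(\xi)=\gamma_\xi(x)H(\xi^*) \label{eq:node}
\end{equation}
at every node. Conditions of this type occur in \cite{Ch,R15}. We shall see that $L(x)$ preserves $\cF(x)$. \emph{The eigenvalues of $A(x)$ are, by definition, those of $L(x)$ on $\cF(x)$, counted with algebraic multiplicity.}

For $0<\rho<1$, let $\cH_\rho$ be the Hardy space of symmetric functions on $\rho<|z|<1/\rho$, with the norm of $L^2(|z|=\rho)$. Let $\cF_\rho=\cF_\rho(x)$ be the subspace defined by Eq.~(\ref{eq:node}) for the nodes with $|\xi|>\rho$. By Eq.~(\ref{eq:nonres}), these finitely many conditions are independent. We call $r$ \emph{admissible} if
\[
0<r<|q|,\qquad r|pq|^{1/2}\max_i(|u_i|,|u_i|^{-1})<1,
\]
and no node has modulus $r$ or $r':=|q|r$. Then the coefficients of $L$ have no pole on $|z|=r$. In $0<|z|\leq r$ the function $c$ is holomorphic, and its only zeros are simple zeros at the nodes.

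\begin{prop}\label{prop:dom}
If $r$ is admissible, then $L(x)$ is a bounded operator from $\cF_{r'}$ to $\cF_r$. In particular it preserves $\cF(x)$.
\end{prop}
\begin{proof}
Suppose first that $x$ is generic. Let $H\in\cF_{r'}$ and $F=H/P$. Fix $\omega=\epsilon p^{j/2}$ with $j\geq0$, and set
\[
\varphi(t)=\mu^{-jt}F(\omega q^t),\qquad b(t)=\mu^jV(\omega q^t).
\]
The function $\varphi$ is holomorphic at those $t\in\frac12\Z$ for which $\omega q^t$ is in the domain of $H$. Eq.~(\ref{eq:node}) says $\varphi(k/2)=\varphi(-k/2)$, and for $j=0$ this holds by symmetry. By Eq.~(\ref{eq:UV}), the function $\mu^{-jt}(AF)(\omega q^t)$ equals
\begin{equation}
b(t)\{\varphi(t+1)-\varphi(t)\}+b(-t)\{\varphi(t-1)-\varphi(t)\}+b_0(t)\varphi(t), \label{eq:local}
\end{equation}
where $b_0(t)=U(\omega q^t)+b(t)+b(-t)$. On $\frac12\Z$, the function $b$ has only the simple poles $0$ and $-1/2$, and $b_0$ is even and regular.

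The residues of (\ref{eq:local}) at $t=\pm1/2$ are multiples of $\varphi(1/2)-\varphi(-1/2)$, and the residue at $t=0$ is a multiple of $\varphi(1)-\varphi(-1)$. Hence they vanish. Up to inversion, these points account for all the poles of the coefficients of $L$. Therefore $LH\in\cH_r$.

Now let $k\geq1$ and $|\omega q^{k/2}|>r$. Split $\varphi$ into its even part and its odd part $\varphi_o$. The even part gives an even contribution to (\ref{eq:local}). The odd part vanishes at all $t\in\frac12\Z$ with $|t|\leq k/2+1$, so its contribution vanishes at $t=\pm k/2$. For $k=1$ we use here that $\varphi_o(t-1)-\varphi_o(t)$ is invariant under $t\to1-t$, and so has a double zero at $t=1/2$. Thus $LH\in\cF_r$.

Boundedness is clear from the norms. For arbitrary $x$, every element of $\cF_{r'}(x)$ is a limit of elements of the spaces for generic parameters, since the defining conditions are independent and continuous in $x$. The assertion follows in the limit.
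\end{proof}

For generic $x$ we have $b(k/2)\neq0$. The same computation then shows, by induction on $k$, that every symmetric holomorphic solution of $LH=EH$ on $\C^*$ satisfies Eq.~(\ref{eq:node}). In this case the eigenvalues are simply the values of $E$ for which such a non-zero solution exists.

\subsection{The determinant} $ $

We use the standard properties of determinants of trace class operators \cite{Si}.

\begin{theorem}\label{thm:det}
(i) For every $x\in\C^8$, the eigenvalues can be numbered as $E_n(x)$ $(n\geq0)$ so that $q^nE_n(x)\to1$. The product (\ref{eq:Xi}) converges to an entire function of $E$, whose zeros are the eigenvalues with their multiplicities.\\
(ii) For every $\varepsilon>0$ we have
\begin{equation}
\frac{\Xi(E;x)}{(E;q)_\infty}\to1\qquad\text{as }E\to\infty\text{ with }\inf_{n\geq0}|1-q^nE|\geq\varepsilon. \label{eq:asym}
\end{equation}
(iii) $\Xi$ is entire in $(E,x)$. It extends holomorphically to $\C\times\mathcal U$, where $\mathcal U$ is an open set containing all $(\delta,\sigma,x)$ which satisfy Eq.~(\ref{eq:nonres}).
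\end{theorem}
\begin{proof}
\emph{Step 1. Coordinates on $\cF_r$ and $\cF_{r'}$.} Fix an admissible $r$ and let $\rho\in\{r,r'\}$. Let $\cK_\rho$ be the closed span of $1,z^{-1},z^{-2},\dots$ in $L^2(|z|=\rho)$, and let $\pi_\rho$ be the orthogonal projection onto it. In the basis $z^n+z^{-n}$ we see that $\pi_\rho:\cH_\rho\to\cK_\rho$ is an isomorphism and that $1-\pi_\rho$ is of trace class on $\cH_\rho$. The restriction from $\cH_\rho$ to any circle $|z|=\mathrm{const}$ inside the annulus is also of trace class.

Let $X$ be the set of nodes with $r'<|\xi|<r$, and let $\ell_\xi$ $(\xi\in X)$ be the Lagrange interpolation polynomials for $X$. For $\xi=\epsilon p^{j/2}q^{k/2}$, let $m_\xi$ be one of $p^j,q^k$ with the larger modulus. Then $|\xi|\leq|m_\xi|<1$, and $H(\xi/m_\xi)=H(\xi^*)$ for symmetric $H$. Define $J_\rho:\cH_\rho\to\cK_\rho$ by
\begin{equation}
J_\rho H=\pi_\rho\Bigl[\frac1{c(z)}\Bigl(H(z)-\sum_{\xi\in X}\gamma_\xi\,\ell_\xi(z)H(z/m_\xi)\Bigr)\Bigr]. \label{eq:J}
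\end{equation}
For $r'\leq|z|\leq r$ we have $|z|<|z/m_\xi|<1/r$. Hence $J_\rho-\pi_\rho c^{-1}$ is of trace class.

The winding number of $1/c$ on $|z|=\rho$ is the number $n_\rho$ of nodes with $|\xi|>\rho$. So the Toeplitz operator $\pi_\rho c^{-1}$ on $\cK_\rho$ has index $n_\rho$. Since $\cF_\rho$ has codimension $n_\rho$, the operator $J_\rho:\cF_\rho\to\cK_\rho$ is Fredholm of index zero. If $H\in\cF_{r'}$, then the function in brackets in Eq.~(\ref{eq:J}) has no pole between the two circles, by Eq.~(\ref{eq:node}). Therefore $J_{r'}H=J_rH$.

Choose a bounded finite rank operator on $\cH_r$, with values in $\C[z^{-1}]$, whose addition makes $J_r:\cF_r\to\cK_r$ invertible. Add it to both $J_r$ and $J_{r'}$. Then $J_{r'}$ is injective on $\cF_{r'}$ and has index zero. We obtain an isomorphism $J:\cF_r\to\cK_r$ which restricts to an isomorphism $\cF_{r'}\to\cK_{r'}$.

\emph{Step 2. A Fredholm determinant.} Let $D$ be the operator $T_q^{-1}$ on $\cK_r$. Then $Dz^{-n}=q^nz^{-n}$, and the range of $D$ is $\cK_{r'}$. Modulo trace class operators from $\cF_{r'}$ to $\cK_r$, Eq.~(\ref{eq:alpha}) gives
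\[
JL\equiv\pi_rc^{-1}\alpha T_q=T_q\pi_{r'}c^{-1}\equiv T_qJ .
\]
Hence there is a trace class operator $K$ on $\cK_r$ such that
\begin{equation}
J(L-E)J^{-1}D=1+K-ED. \label{eq:pencil}
\end{equation}
Set $\Xi_r(E)=\det(1+K-ED)$. Then
\[
\Xi_r(E)=(E;q)_\infty\det\bigl(1+K(1-ED)^{-1}\bigr).
\]
In the limit of Eq.~(\ref{eq:asym}), the diagonal operator $(1-ED)^{-1}$ is bounded by $1/\varepsilon$ and each of its entries tends to zero. So $K(1-ED)^{-1}\to0$ in the trace norm, and $\Xi_r$ satisfies Eq.~(\ref{eq:asym}).

Regard $L$ as an operator in $\cF_r$ with the domain $\cF_{r'}$. If $\Xi_r(E_*)\neq0$, then $(L-E_*)^{-1}$ is of trace class and
\begin{equation}
\Xi_r(E)/\Xi_r(E_*)=\det\bigl((L-E)(L-E_*)^{-1}\bigr). \label{eq:rel}
\end{equation}
Thus the zeros of $\Xi_r$ are the eigenvalues of this operator, with their algebraic multiplicities.

Let $r_1<r$ be admissible. The generalized eigenspaces for $r_1$ are contained in those for $r$, so $\Xi_r/\Xi_{r_1}$ is entire. It tends to $1$ on the circles $\mathcal C_N:|E|=|q|^{1/2-N}$, and therefore it equals $1$. It follows that $\Xi:=\Xi_r$ and the generalized eigenspaces do not depend on $r$. In particular the latter lie in $\cF(x)$.

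\emph{Step 3. The product formula.} Rouch\'e's theorem on $\mathcal C_N$ and on the small circles $|1-q^nE|=\varepsilon$ gives the numbering in (i), with $E_0,\dots,E_{N-1}$ inside $\mathcal C_N$ for large $N$. Set
\[
d(E)=\frac{\Xi(E)}{(E;q)_\infty},\qquad d_N(E)=\prod_{n<N}\frac{E_n-E}{q^{-n}-E}.
\]
The function $d/d_N$ has no zeros or poles inside $\mathcal C_N$. The function $d_N$ has none outside, and $d_N(\infty)=1$. Hence
\[
\frac{d(E)}{d_N(E)}=\exp\Bigl(\frac1{2\pi\sqrt{-1}}\oint_{\mathcal C_N}\frac{\log d(\zeta)}{\zeta-E}\,d\zeta\Bigr)\to1\qquad(N\to\infty),
\]
which is Eq.~(\ref{eq:Xi}).

\emph{Step 4. Dependence on the parameters.} For a fixed $r$, the construction of $K$ uses only finitely many of the inequalities (\ref{eq:nonres}). Near a given $(\delta,\sigma,x)$ we keep $r$, the exponents in $m_\xi$ and the finite rank correction fixed, and we identify $\cH_{r'}$ with $\cK_r$ by $\pi_rT_q$. Then
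\[
H\mapsto\bigl(T_qJ_{r'}H,\ (H(\xi)-\gamma_\xi H(\xi^*))_{|\xi|>r'}\bigr)
\]
is a holomorphic family of bounded operators between fixed spaces. It is invertible at the given point, hence nearby, and the same holds for the corresponding map at the radius $r$. So $J^{-1}D$ and $K$ are holomorphic. The trace class terms above have locally bounded trace norms, because their singular values decay at a locally uniform geometric rate. Hence $\Xi_r$ is holomorphic near the given point. These local functions agree on the dense set of non-resonant parameters, which proves (iii).
\end{proof}

\subsection{The case of real parameters} $ $

Set $t_i=(pq)^{1/2}u_i$, $\Delta(z;x)=\prod_i\Gamma(t_iz^{\pm1})/\Gamma(z^{\pm2})$ and
\[
\langle F,G\rangle_x=\oint_{|z|=1}F(z)G(z)\Delta(z;x)\frac{dz}{2\pi\sqrt{-1}\,z}.
\]
The next proposition compares our eigenvalues with the Hilbert space setting of \cite{R15}.

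\begin{prop}\label{prop:real}
Let $\delta,\sigma,x_1,\dots,x_8$ be purely imaginary, and suppose that $(pq)^{1/2}\max_i(u_i,1/u_i)<q$. Let $\mathcal D$ be the space of symmetric functions holomorphic near $q\leq|z|\leq1/q$. Then $\langle AF,G\rangle_x=\langle F,AG\rangle_x$ on $\mathcal D$. The operator $A$ on $\mathcal D$ is essentially self-adjoint in the symmetric $L^2$ space with the weight $\Delta$, and its spectrum consists of the $E_n(x)$.
\end{prop}
\begin{proof}
The hypothesis implies $p<q$ and $t_i<1$. Hence
\[
\Delta(z;x)V(z)=\frac{\prod_i\Gamma(qt_iz)\Gamma(t_i/z)}{\Gamma(q^2z^2)\Gamma(z^{-2})}
\]
is holomorphic on $1\leq|z|\leq1/q$. It is invariant under $z\to1/(qz)$. Moving the contour to $|z|=q^{-1/2}$, we see that $\oint\Delta V\,F(qz)G(z)\,dz/z$ is symmetric in $F$ and $G$. The term with $T_q^{-1}$ gives the same integral. This proves the first assertion. Since the parameters are real, $A$ is a symmetric operator.

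By Eq.~(\ref{eq:pencil}), we have $\|J(L-E)^{-1}J^{-1}-D(1-ED)^{-1}\|=o(1/|E|)$ on $\mathcal C_N$. So the Riesz projections of $L$ for $\mathcal C_N$ tend strongly to the identity, and the generalized eigenfunctions $H$ span a dense subspace of $\cF_r$. The space $\cF_r$ is dense in the symmetric $L^2$ space of the unit circle, because no non-zero finite combination of point evaluations is bounded there. As $P$ has no zeros in $q\leq|z|\leq1/q$, the functions $H/P$ form a complete system contained in $\mathcal D$. Since $A$ is symmetric, they are eigenfunctions, and the proposition follows.
\end{proof}

\section{Kernel function and $W(E_8)$-symmetry of the determinant}\label{sec:E8}

Set $x'=(\phi|x)\phi-x$ and $s=(u_1\cdots u_8)^{-1/4}$. The map $x\mapsto x'$ is minus the reflection in $\phi$. It preserves $s$ and $\mu=pq/s^2$, and $u_i'=1/(su_i)$. The following kernel identity is due to Ruijsenaars \cite{R09,R15}. We include a proof, since the exact additive constant in $U$ matters here.

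\begin{prop}\label{prop:kernel}
The function $S(z,w)=\Gamma(sz^{\pm1}w^{\pm1})$ satisfies $A(x)_zS=A(x')_wS$, where the subscript indicates the variable.
\end{prop}
\begin{proof}
Set $R(z,w;x)=V(z;x)\,\theta(szw^{\pm1})/\theta(sw^{\pm1}/(qz))$. By Eq.~(\ref{eq:UV}) and $\mu=pq/s^2$, it is invariant under $z\to pz$ and under $w\to pw$. The difference of the two sides, divided by $S$, is
\begin{align*}
\Phi={}&R(z,w;x)+R(1/z,w;x)+U(z;x)\\
&-R(w,z;x')-R(1/w,z;x')-U(w;x').
\end{align*}
For general $w$, this is a symmetric elliptic function of $z$ with at most simple poles. There are none at $z=\epsilon p^{j/2}$, by symmetry. At $z=\epsilon p^{j/2}q^{-1/2}$ we have $R/V=\mu^j$, so the pole cancels by Eq.~(\ref{eq:UV}). At $qzw=s$, the terms $R(z,w;x)$ and $R(w,z;x')$ have the common singular factor $\theta(szw)/\theta(s/(qzw))$. The remaining factors take the values
\[
\frac{\prod_i\theta(t_iz)}{\theta(z^2)\theta(w^2)}\qquad\text{and}\qquad\frac{\prod_i\theta(t_i'w)}{\theta(z^2)\theta(w^2)},
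\]
which agree because $t_iz\cdot t_i'w=p$. The other possible poles are obtained by inverting $z$ or $w$. Since $\Phi$ changes sign under $(z,w,x)\to(w,z,x')$, we conclude that $\Phi=C(x)$ is independent of $z$ and $w$, with $C(x')=-C(x)$. The function $C$ is entire.

Let $\lambda=v_1+v_2$ and $m=1/(pu_1u_2)$. The substitution $(x,w)\to(x+\lambda,-w)$ changes the signs of $s$ and of all $u_i'$, and it fixes the first five terms of $\Phi$. The substitution $(x,w)\to(x+\lambda\delta,p^{-1/2}w)$ multiplies each of these five terms by $m$. Indeed, it multiplies each $\Pi_\omega(x)$ by $m$. It multiplies the two factors of $R(z,w;x)$ by $m/(qz^2)$ and $qz^2$, and those of $R(w,z;x')$ by $mp^2/(sw)^2$ and $(sw/p)^2$.

It follows that $C(x+\lambda)-C(x)$ and $C(x+\lambda\delta)-mC(x)$ are linear combinations of the four functions $\chi(w/\omega)$. These functions have disjoint sets of poles, so both differences vanish. The same holds for all $v_i+v_j$ $(i\neq j)$, and these vectors generate $Q(D_8)$. Hence
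\[
C(x)=\sum_{\nu\in\Z^8\cup(\phi+\Z^8)}C_\nu\,p^{(\nu|\nu)/2}e((\nu|x)),
\]
where $C_\nu$ depends only on $\nu$ modulo $Q(D_8)$. The four classes are represented by $0,\phi,v_1,\phi-v_1$. The map $\nu\mapsto\nu'$ fixes the first two vectors and sends the last two outside $\Z^8\cup(\phi+\Z^8)$. Therefore $C(x')=-C(x)$ forces $C=0$.
\end{proof}

\begin{theorem}\label{thm:E8}
The function $\Xi(E;x)$ is invariant under the action of $W(E_8)$ on $x$.
\end{theorem}
\begin{proof}
The operator $L(x)$ and the space $\cF(x)$ are unchanged by permutations and even sign changes of the $x_i$. So it suffices to prove $\Xi(E;x)=\Xi(E;x')$.

Take $\sigma$ and $x$ purely imaginary with $s<q^3$. Then take $\delta$ purely imaginary and non-resonant, with $p$ so small that
\[
(pq)^{1/2}<s,\qquad (pq)^{1/2}\max_i(u_i,1/u_i,u_i',1/u_i')<q^3 .
\]
Any $r\in(q^2,q)$ is admissible for $x$ and $x'$. The annulus $r'\leq|z|\leq1/r'$ contains no nodes and no zeros of $P$. Hence, for both parameters, we may compute the eigenvalues from $A:\cH_{r'}\to\cH_r$.

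Set $(\mathcal IF)(z)=\langle S(z,\cdot),F\rangle_{x'}$. This function is holomorphic for $s<|z|<1/s$, so it lies in $\cH_{r'}$. For $|z|=1$ we have $S(z,\cdot)\in\mathcal D$. Thus Propositions \ref{prop:real} and \ref{prop:kernel} give $A(x)\mathcal I=\mathcal IA(x')$ on $\cH_{r'}$. For $|z|=|w|=1$,
\[
S(z,w)=\exp\sum_{n\geq1}\frac{s^n-(pq/s)^n}{n(1-p^n)(1-q^n)}(z^n+z^{-n})(w^n+w^{-n}).
\]
So $S$ is a uniformly convergent sum, with positive coefficients, of the products $M(z)M(w)$, where $M$ runs over all monomials in the real functions $z^n+z^{-n}$. If $\mathcal IF=0$, then integration against $\overline F\Delta$ shows that $F\Delta$ is orthogonal to every $M$, and so $F=0$.

Hence the multiplicity of any eigenvalue for $x'$ is at most its multiplicity for $x$. The quotient $\Xi(E;x)/\Xi(E;x')$ is therefore entire in $E$, and it equals $1$ by Eq.~(\ref{eq:asym}).

We have proved the equality at the non-resonant points of a non-empty open subset of $(\sqrt{-1}\,\mathbb R)^{10}$. The set of all non-resonant $(\delta,\sigma,x)$ is the complement of countably many complex hyperplanes in a convex domain. It is dense and connected, so every open subset of the domain containing it is connected. The theorem follows from Theorem \ref{thm:det} (iii) and the identity theorem.
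\end{proof}

\section{Hirota equations for the spectral determinant}\label{sec:Hirota}

In \S\ref{sec:aux} and \S\ref{sec:cas} we assume that $x$ is generic.

\subsection{The sixteen points $x+v_i\delta$ and $x-v_i\delta$}\label{sec:aux} $ $

Let $a$ be one of the sixteen vectors $\pm v_i$. Set
\begin{gather*}
w_a=p^{1/2}e((a|x)),\qquad z_a=q^{1/2}w_a,\qquad G_a(z)=(z_az^{\pm1};q)_\infty,\\
\Xi_a(E)=\Xi\bigl(e(-(a|x))E;x+a\delta\bigr).
\end{gather*}
We introduce the auxiliary operator
\[
L^\sharp=\beta(z)T_q+\beta(1/z)T_q^{-1}+U^\sharp(z),\qquad\beta(z)=q^{1/2}z\,\alpha(z),
\]
where $U^\sharp$ is obtained from $U$ by changing the signs of $\Pi_{-1}$ and $\Pi_{-p^{1/2}}$. The shift $x\to x+a\delta$ multiplies $\Pi_\epsilon$ and $\Pi_{\epsilon p^{1/2}}$ by $-\epsilon/w_a$, and it multiplies $\alpha(z)$ by
\[
\frac{1-q^{1/2}z/w_a}{1-q^{1/2}w_az}=-\frac{q^{1/2}z}{w_a}\,\frac{G_a(qz)}{G_a(z)} .
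\]
Hence, for all sixteen vectors,
\begin{equation}
(L^\sharp+p^{1/2}E)\,G_a=-w_aG_a\,\bigl(L(x+a\delta)-e(-(a|x))E\bigr). \label{eq:gauge}
\end{equation}

The conditions at the nodes are compatible with this relation. Let $\xi=\omega q^{k/2}$ with $\omega=\epsilon p^{j/2}$. For $a=v_i$, Eq.~(\ref{eq:gamma}) gives
\[
\frac{\gamma_\xi(x+a\delta)}{\gamma_\xi(x)}=p^{jk/2}\prod_{n\in I_k}\frac{1-q^{-n}/(\omega w_a)}{1-\omega q^n/w_a},\qquad
\frac{G_a(\xi)}{G_a(\xi^*)}=\prod_{n\in I_k}\frac{1-w_aq^{-n}/\omega}{1-\omega w_aq^n}.
\]
The same formulas hold for $a=-v_i$, by changing the sign of $x_i$. The product of the two expressions is $p^{jk/2}\omega^{-2k}=p^{-jk/2}$, which does not depend on $a$. Define $\cF^\sharp$ and $\cF^\sharp_\rho$ like $\cF$ and $\cF_\rho$, with $p^{-jk/2}\gamma_\xi(x)$ in place of $\gamma_\xi(x)$. Then $G_a\cF_\rho(x+a\delta)\subset\cF^\sharp_\rho$.

\begin{prop}\label{prop:values}
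There are non-zero constants $k_a$, independent of $E$, with the following property. If $\Xi_a(E)\neq0$ for some $a$, then the kernel of $L^\sharp+p^{1/2}E$ in $\cF^\sharp$ is one-dimensional, and it is spanned by a function $\Psi_E$ such that
\[
\Psi_E(z_b)=k_b\,\Xi_b(E)\qquad\text{for all sixteen vectors }b.
\]
\end{prop}
\begin{proof}
Choose $r$ admissible for all $x+a\delta$, such that $r<|z_a|<1/r$ and no $G_a$ vanishes on $|z|=r$ or $|z|=r'$. For generic parameters, the proof of Proposition \ref{prop:dom} uses only the germs of $H$ at points $\epsilon p^{j/2}q^{k/2}$ $(j,k\in\Z)$. The function $G_a$ does not vanish at these points, and all poles of the coefficients of $L^\sharp$ are among them. Applying that proof to $\Psi/G_a$, we see from Eq.~(\ref{eq:gauge}) that $L^\sharp$ maps $\cF^\sharp_{r'}$ to $\cF^\sharp_r$. Define
\[
B_a(E):\cF^\sharp_{r'}\to\cF^\sharp_r\oplus\C,\qquad\Psi\mapsto\bigl((L^\sharp+p^{1/2}E)\Psi,\ \Psi(z_a)\bigr).
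\]
It maps $G_a\cF_{r'}(x+a\delta)$ into $G_a\cF_r(x+a\delta)\oplus0$, and on these subspaces it is given by Eq.~(\ref{eq:gauge}).

Let $N$ be the number of $n\geq0$ with $|q^nz_a|>r$. The zeros of $G_a$ are simple, and they are the points $q^nz_a$ $(n\geq0)$ and their inverses. By interpolation with symmetric Laurent polynomials, the values at $q^nz_a$ $(0\leq n\leq N)$ are coordinates on the quotient of the source of $B_a$ by the above subspace. The component in $\C$, followed by the values at $q^nz_a$ $(0\leq n<N)$, gives coordinates on the quotient of the target. Since $\beta(1/z_a)=0$, the induced map on the quotients is triangular, with the diagonal entries
\[
1,\ \beta(z_a),\ \beta(qz_a),\ \dots,\ \beta(q^{N-1}z_a).
\]
They are non-zero and independent of $E$. Hence $B_a(E)$ is invertible exactly when $\Xi_a(E)\neq0$. Fix $E_*$ at which no $\Xi_a$ vanishes. By Eq.~(\ref{eq:rel}),
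\begin{equation}
\det\bigl(B_a(E)B_a(E_*)^{-1}\bigr)=\Xi_a(E)/\Xi_a(E_*). \label{eq:detB}
\end{equation}

Suppose $\Xi_a(E)\neq0$. Then the kernel of $L^\sharp+p^{1/2}E$ in $\cF^\sharp_{r'}$ is spanned by one function $\Psi_E$, and $\Psi_E(z_a)\neq0$. As this holds for arbitrarily small $r$, we have $\Psi_E\in\cF^\sharp$. The operator $B_b(E)B_a(E)^{-1}$ does not change the first component, and it multiplies $0\oplus\C$ by $\Psi_E(z_b)/\Psi_E(z_a)$. So this ratio is its determinant. Computing $\det(B_b(E)B_a(E_*)^{-1})$ in two ways by Eq.~(\ref{eq:detB}), we obtain
\[
\frac{\Psi_E(z_b)}{\Psi_E(z_a)}\,\frac{\Xi_a(E)}{\Xi_a(E_*)}=\frac{\Xi_b(E)}{\Xi_b(E_*)}\,\frac{\Psi_{E_*}(z_b)}{\Psi_{E_*}(z_a)} .
\]
After rescaling $\Psi_E$, this is the assertion with $k_b=\Psi_{E_*}(z_b)/\Xi_b(E_*)$.
\end{proof}

\subsection{A Casorati determinant}\label{sec:cas} $ $

Since $U^\sharp$ is elliptic, the functions $\Psi(p^{1/2}z)$ and $\Psi(p^{-1/2}z)$ satisfy gauge equivalent equations. Their Casorati determinant gives a theta function with the nome $q$.

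\begin{prop}\label{prop:cas}
Let $\Psi$ be a symmetric holomorphic solution of $(L^\sharp+p^{1/2}E)\Psi=0$ on $\C^*$. Set $\Lambda(y)=\prod_{i=1}^8(y+y^{-1}-u_i-u_i^{-1})$ and
\[
h(y)=\frac{\Psi((pq)^{1/2}y^{\pm1})-pq^2\Lambda(y)\,\Psi((p/q)^{1/2}y^{\pm1})}{c((pq)^{1/2}y^{\pm1})}.
\]
Then $h$ is holomorphic on $\C^*$ and $h(qy)=q^{-1}y^{-2}h(y)$.
\end{prop}
\begin{proof}
We eliminate $U^\sharp+p^{1/2}E$ from the equations for $\Psi$ at $p^{1/2}z$ and at $p^{-1/2}z$. By the symmetry of $\Psi$, the result is $Z(z)=Z(1/z)$, where
\[
Z(z)=\beta(p^{1/2}z)\Psi(p^{1/2}qz)\Psi(p^{-1/2}z)-\beta(p^{-1/2}z)\Psi(p^{-1/2}qz)\Psi(p^{1/2}z).
\]
From Eq.~(\ref{eq:alpha}) we have
\[
\frac{\beta(p^{-1/2}z)}{\beta(p^{1/2}z)}=\frac1p\cdot\frac{p^2}{q^2z^8}\prod_{i=1}^8(1-q^{1/2}u_iz)(1-q^{1/2}z/u_i)=pq^2\Lambda(q^{1/2}z).
\]
Together with $\alpha(z)=c(z)/c(qz)$, this gives
\[
Z(z)=(pq)^{1/2}\,c(p^{1/2}z^{\pm1})\,z\,h(q^{1/2}z).
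\]
Thus $zh(q^{1/2}z)$ is symmetric. The function $h$ is also symmetric, and the two symmetries imply $h(qy)=q^{-1}y^{-2}h(y)$. In particular the order of a pole of $h$ is constant along each orbit $q^{\Z}y$.

The denominator of $h$ is
\[
c((pq)^{1/2}y^{\pm1})=\theta(y^{-2};q)\cdot\theta(y^2;p)\prod_{i=1}^8(pq\,u_i^{\pm1}y^{\pm1};p,q)_\infty .
\]
Since $x$ is generic, the zeros of the factors after $\theta(y^{-2};q)$ fill at most a half-line of any orbit $q^\Z y$. Hence $h$ can only have simple poles, on the orbits of $\pm1$ and $\pm q^{1/2}$. The two symmetries exclude simple poles at these four points.
\end{proof}

\subsection{The Hirota equations} $ $

For any vector $a$ in a frame, set
\[
M_a(E)=\Xi\bigl(e(-(a|x))E;x+a\delta\bigr)\,\Xi\bigl(e((a|x))E;x-a\delta\bigr).
\]
Fix $t$, and let $E=q^{-n}e(t)$ with $n\to\infty$. By Eq.~(\ref{eq:asym}) and the quasi-periodicity of $\theta(\,\cdot\,;q)$,
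\begin{equation}
q^{n(n+1)}e(-(2n+1)t)\,M_a(q^{-n}e(t))\to[t\pm(a|x)], \label{eq:Mlim}
\end{equation}
locally uniformly in $t$ away from the zeros of the right hand side. We can now prove the main theorem.

\begin{theorem}\label{thm:main}
Assume Eq.~(\ref{eq:nonres}). For every frame $a_1,a_2,a_3$, every $x\in\C^8$ and every $E\in\C$, we have
\begin{equation}
\sum_{(i,j,k)}[(a_j\pm a_k|x)]\,M_{a_i}(E)=0. \label{eq:main}
\end{equation}
For every $\kappa\in\C$, the function (\ref{eq:tau}) is an entire $W(E_8)$-invariant $\tau$-function of the elliptic Painlev\'e equation.
\end{theorem}
\begin{proof}
By Theorem \ref{thm:E8} and the transitivity on frames, we may take $a_i=v_i$. By continuity we may take $x$ generic. Apply Proposition \ref{prop:cas} to the function $\Psi_E$ of Proposition \ref{prop:values}, and denote the result by $h_E$. Since $\Lambda(u_i)=0$, we have
\[
k_{v_i}k_{-v_i}M_{v_i}(E)=\Psi_E(z_{v_i})\Psi_E(z_{-v_i})=c((pq)^{1/2}u_i^{\pm1})\,h_E(u_i)
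\]
for all $E$ outside a discrete set. The holomorphic solutions of $h(qy)=q^{-1}y^{-2}h(y)$ form a two-dimensional space which does not depend on $E$. Hence there is a relation $\sum_{i=1}^3d_iM_{v_i}(E)=0$, where $(d_1,d_2,d_3)\neq0$ is independent of $E$.

Eq.~(\ref{eq:Mlim}) gives $\sum_id_i[t\pm x_i]=0$ for all $t$. No two of the functions $[t\pm x_i]$ are proportional, so their linear relation is unique up to a factor. It is the three-term identity $\sum_{(i,j,k)}[x_j\pm x_k][t\pm x_i]=0$. This proves Eq.~(\ref{eq:main}).

Finally, if $(a|a)=1$, then $\tau(x\pm a\delta)=M_a(E)$ with
\begin{equation}
E=\kappa\,e\bigl(-((x|x)+\delta^2)/2\delta\bigr). \label{eq:Ekappa}
\end{equation}
So Eq.~(\ref{eq:main}) implies Eq.~(\ref{eq:ORG}).
\end{proof}

\section{On the initial-value space and the accessory parameter}\label{sec:ini}

In this section $x$ is generic and $\tau$ is the function (\ref{eq:tau}).

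\subsection{The curve of initial values} $ $

Set $\hat x=x+\phi\delta/2$, $\hat v_i=v_i-\phi/2$ and $\eta=(\phi|x)/2+\delta/4$. Then $\hat x+\hat v_i\delta=x+v_i\delta$ and $(\hat v_i|\hat x)=x_i-\eta$. In the $\tau$-function formalism \cite{KMNOY,N}, the dependent variables of the elliptic Painlev\'e equation can be taken as
\[
f=\frac{\tau(x\pm v_1\delta)}{\tau(x\pm v_2\delta)},\qquad g=\frac{\tau(\hat x\pm\hat v_1\delta)}{\tau(\hat x\pm\hat v_2\delta)}.
\]
The initial-value space is the blow-up of $\mathbb P^1\times\mathbb P^1$ at the eight points $t=x_i$ of the smooth elliptic curve
\[
\mathcal E:\quad(f,g)=\Bigl(\frac{[t\pm x_1]}{[t\pm x_2]},\ \frac{[t-\eta\pm(x_1-\eta)]}{[t-\eta\pm(x_2-\eta)]}\Bigr),\qquad t\in\C/(\Z+\Z\sigma).
\]
In this formalism $\tau(x+v_i\delta)=0$ is the equation of the $i$-th exceptional curve. For our solutions it is the eigenvalue condition for $A(x+v_i\delta)$. The following theorem shows that their initial values are not confined to $\mathcal E$, or to any other algebraic curve.

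\begin{theorem}
The image of the map $\C\ni\kappa\mapsto(f,g)$ is Zariski dense in $\mathbb P^1\times\mathbb P^1$.
\end{theorem}
\begin{proof}
The functions $f$ and $g$ are meromorphic in $\kappa$. So the map is holomorphic, and the Zariski closure of its image is irreducible. Write $E=q^{-n}e(t)$ in Eq.~(\ref{eq:Ekappa}). The corresponding value for $\hat x$ is $q^{-n}e(t-\eta)$. By Eq.~(\ref{eq:Mlim}), for general $t$ the point $(f,g)$ tends to the point $t$ of $\mathcal E$ as $n\to\infty$. Hence the closure contains $\mathcal E$.

Suppose that it equals $\mathcal E$. For general $t_0$, the images of the circles $t\in t_0+\mathbb R/\Z$ converge uniformly to a non-contractible loop in $\mathcal E$. But each of these images is contractible in $\mathcal E$, because the map is defined on all of $\C$. This is a contradiction.
\end{proof}

\subsection{The accessory parameter at a zero of $\tau$} $ $

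Let $\tilde L=\tilde\alpha(z)T_p+\tilde\alpha(1/z)T_p^{-1}+\tilde U(z)$ be the modular partner of $L$, obtained by exchanging $p$ and $q$. It has the same nome and step as the Painlev\'e equation (\ref{eq:ORG}). The space $\cF(x)$ and the function $c$ are unchanged by the exchange, so $\tilde L$ preserves $\cF(x)$. The operator
\[
c^{-1}Lc=T_q+U(z)+V(1/z)V(z/q)T_q^{-1}
\]
has $p$-periodic coefficients, and likewise $c^{-1}\tilde Lc$ has $q$-periodic coefficients. Hence $L$ and $\tilde L$ commute, as in \cite{R15}. In \cite{STT} the accessory parameter is read off from the position on an exceptional curve. The spectral counterpart is the following formula.

\begin{theorem}
Let $E$ be an eigenvalue of $L(x)$ and set $\kappa=E\,e((x|x)/2\delta)$, so that $\tau(x)=0$. Write $\tau_{ij}=\tau(x+(v_i+v_j)\delta)$, and suppose $\tau_{12}\tau_{13}\neq0$. This holds for all but finitely many eigenvalues. Then the eigenfunction $H$ is unique up to a factor, and $\tilde LH=\tilde EH$ with
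\[
\tilde E=C_0\,\frac{\tau_{11}\tau_{23}}{\tau_{12}\tau_{13}}+\tilde U(t_1).
\]
Here $t_1=(pq)^{1/2}u_1$, and $C_0\neq0$ depends on $\delta,\sigma,x$ but not on the eigenvalue $E$.
\end{theorem}
\begin{proof}
For $j=2,3$ we have $\tau_{1j}=\Xi(E/(pu_1u_j);x+(v_1+v_j)\delta)$. Since $pu_1u_j\notin q^\Z$, this is non-zero for $E=E_n(x)$ with $n$ large, by Theorem \ref{thm:det}.

Apply Proposition \ref{prop:values} with $x+v_i\delta$ in place of $x$, for $i=1$ and $i=3$, and with the energy given by Eq.~(\ref{eq:Ekappa}) at that point. The sixteen determinants are then the numbers $\tau(x+v_i\delta+b\delta)$, and one of them is non-zero. By Eq.~(\ref{eq:gauge}), the one-dimensional kernel contains $G_{-v_i}H$ for every eigenfunction $H$. So $H$ is unique up to a factor, and therefore it is an eigenfunction of $\tilde L$.

Compare the values for $b=v_1$ and $b=v_2$. We find $H(t_1)H(t_2)\neq0$ and
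\[
\frac{H(pt_1)}{H(t_2)}=C_1\frac{\tau_{11}}{\tau_{12}},\qquad\frac{H(t_2)}{H(t_1)}=C_2\frac{\tau_{23}}{\tau_{13}},
\]
where $C_1$ and $C_2$ are non-zero and independent of $E$. Since $\tilde\alpha(1/t_1)=0$, the equation $\tilde LH=\tilde EH$ at $z=t_1$ reads
\[
\tilde E=\tilde\alpha(t_1)\frac{H(pt_1)}{H(t_1)}+\tilde U(t_1).
\]
This is the formula, with $C_0=\tilde\alpha(t_1)C_1C_2\neq0$.
\end{proof}

\end{document}
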